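\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hk}{{/\!\!/\!\!/}}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Degenerate trihyperk\"ahler reduction\\ and obstructed instanton bundles on $\CP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jardim and Verbitsky state that the trihyperk\"ahler reduction of a flat space embeds in the space of regular twistor sections of the hyperk\"ahler quotient. They deduce that the moduli spaces of instanton bundles on $\CP^3$ are smooth. We show that these statements are false. The embedding theorem holds on an open subset, where it has a short proof, and the reduced forms degenerate at every other point.

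The moduli space of framed instanton bundles of rank $r$ and charge $c$ is not a manifold of dimension $4rc$ when $r\geq4$ and $c\geq6$. In rank $2$, we use factorizations of $y^n-1$ to construct singular points of the moduli space of mathematical instanton bundles, for infinitely many charges.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{An overview}

The main theorem of \cite{JV} is Theorem 5.11 (we use the numbering of the version of August 2013). It concerns a compact group $G$ acting on a flat hyperk\"ahler manifold $M$ with smooth quotient $M\hk G$. It asserts that the trihyperk\"ahler reduction of the space of twistor sections of $M$ has an open embedding into $\Sec_0(M\hk G)$, compatible with the trisymplectic structures. Here $\Sec_0$ denotes the space of \emph{regular} sections, whose normal bundle is a sum of copies of $\cO(1)$.

Two consequences are drawn from it. The moduli space $\mathcal F_\ell(r,c)$ of instanton bundles of rank $r$ and charge $c$, framed along a line $\ell$, is said to be a trisymplectic manifold of dimension $4rc$ \cite[Theorem 8.3]{JV}. The moduli space $\mathcal I(c)$ of mathematical instanton bundles is said to be a manifold of dimension $8c-3$ \cite[Theorem 8.6]{JV}.

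Our aim was a simpler proof of these results. \textbf{We cannot prove them at full strength, because all three are false as stated.} We give a short proof of the part of the main theorem which survives for linear actions, the case needed for instantons, and a counterexample to each statement. No result of \cite{JV} is used in the proofs.

\subsection{Trihyperk\"ahler reduction}

Let $\cS$ be the reduction for a linear action, and let $\Psi:\cS\to\Sec(M\hk G)$ be the tautological map to the space of all twistor sections (Subsection \ref{tautological}). Put $\cS_0=\Psi^{-1}(\Sec_0(M\hk G))$.

\begin{theorem}\label{reduction}
\begin{description}
\item[(i)] The subset $\cS_0\subset\cS$ is open and smooth, and the reduced forms make it trisymplectic. The map $\Psi:\cS_0\to\Sec_0(M\hk G)$ is an open embedding which preserves the trisymplectic structures.
\item[(ii)] At each point of $\cS\setminus\cS_0$, all the reduced forms are degenerate.
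\item[(iii)] There is an action of $U(1)$ on $\mathbb H^4$ for which $\cS_0\neq\cS$.
\end{description}
\end{theorem}

Parts (ii) and (iii) contradict \cite[Theorem 5.11]{JV}. The method is the usual twistor description of a quotient \cite{HKLR}. Conditions ensuring that a section of a quotient is regular were studied by Bielawski \cite{Bi}. Non-regular sections for the Eguchi--Hanson space already appear in a computation of Hitchin \cite{Hi}; see \cite[Example 2.1]{BP}.

\subsection{Instanton bundles on $\CP^3$}

An \emph{instanton bundle} is a vector bundle $E$ on $\CP^3$ with $c_1(E)=0$ for which $H^0(E(-1))$, $H^1(E(-2))$, $H^2(E(-2))$ and $H^3(E(-3))$ vanish. Its \emph{charge} is $c_2(E)$. A \emph{mathematical instanton bundle} is a rank $2$ bundle with $c_1(E)=0$ and $H^0(E)=H^1(E(-2))=0$. It is stable, and it is an instanton bundle by Serre duality.

Smoothness of $\mathcal I(c)$ is known for $c\leq5$ independently of \cite{JV}; see \cite{KO,CTT}. Hauzer and Langer \cite[Section 8.2]{HL} proved smoothness of $\mathcal F_\ell(r,c)$ in some cases. Halic and Tajarod \cite{HT} studied the unobstructed open set on which $(\End E)(-2)$ has no cohomology. Tikhomirov \cite[Theorem 1.1]{T} proved that $\mathcal I(c)$ is an integral scheme of dimension $8c-3$ for every odd $c$.

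Degeneracy of the forms would still allow the moduli spaces to be smooth. The next two theorems rule this out.

\begin{theorem}\label{ranktwo}
For infinitely many odd $c$ there is a mathematical instanton bundle $E$ of charge $c$ with $H^2(\End E)\neq0$. The Zariski tangent space of $\mathcal I(c)$ at $E$ has dimension greater than $8c-3$, and $E$ is a singular point of the variety $\mathcal I(c)$.
\end{theorem}

\begin{theorem}\label{framed}
The space $\mathcal F_\ell(r,c)$ has a Zariski tangent space of dimension greater than $4rc$ whenever $r\geq4$ and $c\geq6$. The same holds for every $r\geq2$ if $c$ is one of the charges in Theorem \ref{ranktwo}.
\end{theorem}

The first assertion of Theorem \ref{framed} takes a few lines, and Subsection \ref{framedsection} proves it without using the earlier sections.

For Theorem \ref{ranktwo}, we attach a rank $2$ bundle to each factor $a(y)$ of $1-y^n$. It is an instanton bundle if the roots of $a$ satisfy an interpolation condition. It is obstructed if $a(y)^2\equiv1-4y \pmod{y^5}$ and $n$ is large compared with $\deg a$. Section \ref{roots} shows that these conditions can be met together. The resulting charges are very large, and we do not determine the least $c$ for which $\mathcal I(c)$ is singular.

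The construction of rank $2$ bundles from $4\times4$ skew matrices with zero Pfaffian is known; see Kumar, Peterson and Rao \cite{KPR}. Our particular matrices are related to the spectral curves $\prod(w-a_iz)=0$ of axially symmetric hyperbolic monopoles \cite[Section 7]{MNS}.

\section{Trisymplectic reduction and hyperk\"ahler reduction}

\subsection{The tautological map}\label{tautological}

Let a compact group $G$ act linearly on a quaternionic Hermitian space $V$, preserving its structure. Regard $V$ as a complex vector space with symplectic form $\Omega$. Let $\g$ be the Lie algebra of $G_\C$, and $\mu:V\to\g^*$ the quadratic moment map. Let $M\subset V$ be the open set of points with closed $G_\C$-orbit and trivial stabilizer. The action of $G_\C$ on $M$ is free and proper, and the quotient $M\hk G$ at level zero is smooth. Denote its complex dimension by $m$.

As in \cite[Sections 6 and 8.1]{JV}, we consider sections $X=zX_1+wX_2$ of $V\otimes\cO(1)$ whose values lie in $M$ for all $(z,w)\neq0$. The reduction is
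\[
\cS=\{X \mid \mu(X)=0 \text{ in } \g^*\otimes H^0(\cO(2))\}/G_\C .
\]
Each $\lambda\in H^0(\cO(2))^*$ gives a constant $2$-form $\lambda\circ\Omega$ on $V\otimes H^0(\cO(1))$. Its restriction to $\{\mu(X)=0\}$ is invariant and annihilates the orbit directions. It therefore descends to $\cS$. We call these the \emph{reduced forms}.

A $3$-dimensional space of closed holomorphic $2$-forms on a $2m$-manifold is \emph{trisymplectic} if, at every point, its non-zero members have rank $m$ on a non-degenerate quadric cone and rank $2m$ off it.

The twistor space of $M\hk G$ is the fibrewise quotient of $\{\mu=0\}$ by $G_\C$ \cite{HKLR}. So $X$ projects to a twistor section $\Psi(X)$. Its normal bundle $\cN$ is the cohomology of the monad
\begin{equation}\label{monad}
\g\otimes\cO\longrightarrow V\otimes\cO(1)
\stackrel{d\mu}{\longrightarrow}\g^*\otimes\cO(2).
\end{equation}
The first arrow is the infinitesimal action, which is injective on fibres. The second is its transpose with respect to $\Omega$. Thus $\Omega$ induces a non-degenerate pairing $\Lambda^2\cN\to\cO(2)$.

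\begin{proof}[Proof of Theorem \ref{reduction} (i), (ii)]
The terms of \eqref{monad} have no $H^1$. Hence the complex of their global sections has middle cohomology $H^0(\cN)$ and cokernel $H^1(\cN)$. This complex is the linearization of the action and of the equation $\mu(X)=0$. It follows that $T_X\cS=H^0(\cN)$, and that $\cS$ is smooth wherever $H^1(\cN)=0$. The reduced forms are the compositions
\begin{equation}\label{forms}
\Lambda^2H^0(\cN)\longrightarrow H^0(\cO(2))\stackrel{\lambda}{\longrightarrow}\C .
\end{equation}

The set $\cS_0$ is open by semicontinuity. At its points, $\cN=W\otimes\cO(1)$ with $W$ symplectic, so $\cS_0$ is smooth. The form \eqref{forms} is the tensor product of the form on $W$ with the symmetric form $(f,g)\mapsto\lambda(fg)$ on $H^0(\cO(1))$. For $\lambda\neq0$, its rank is $m$ if the discriminant of the latter form vanishes, and $2m$ otherwise. So $\cS_0$ is trisymplectic.

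The differential of $\Psi$ is the identity of $H^0(\cN)$, and \eqref{forms} also defines the forms on $\Sec_0(M\hk G)$. Two lifts of the same section differ by a holomorphic map $\CP^1\to G_\C$, which is constant because $G_\C$ is affine. Hence $\Psi$ is injective, and (i) follows.

At any other point, write $\cN=\cN_+\oplus\cN_1\oplus\cN_-$, collecting the line summands of degree $\geq2$, $1$ and $\leq0$. Since $\cN\cong\cN^*(2)$, the bundles $\cN_\pm$ have the same positive rank. Therefore $h^0(\cN_+)>h^0(\cN_-)$. For degree reasons, $\cN_+$ is orthogonal to $\cN_+\oplus\cN_1$. So each form \eqref{forms} has a non-zero null vector in $H^0(\cN_+)$.
\end{proof}

\begin{remark}
For the ADHM data, $\cS$ is $\mathcal F_\ell(r,c)$ \cite{FJ,HL}. Thus \cite[Theorem 8.3]{JV} holds on the open set $\cS_0$, and its trisymplectic structure extends to no larger set. The set $\cS_0$ contains the horizontal sections, that is, the instantons on $\mathbb R^4$.
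\end{remark}

\subsection{An example: a circle action}

\begin{proof}[Proof of Theorem \ref{reduction} (iii)]
Let $U(1)$ act on $V=\C^4\oplus(\C^4)^*$ with weights $1$ and $-1$. Then $\mu(x,\xi)=\xi(x)$ and $M=\{x\neq0,\ \xi\neq0\}$. The section
\[
x=(z,w,0,0),\qquad \xi=(0,0,z,w)
\]
defines a point of $\cS$. In \eqref{monad}, the summand $\cO(1)^4$ with coordinates $x_1,x_2,\xi_3,\xi_4$ is killed by $d\mu$. The first arrow maps $\cO$ into this summand by $(z,w,-z,-w)$, with cokernel $\cO(2)\oplus\cO(1)^2$. So $\cN$ contains $\cO(2)$, and the section is not regular.
\end{proof}

\begin{remark}
Along a section, the real moment map is proportional to
$(|x|^2-|\xi|^2)/(|z|^2+|w|^2)$. In the example it vanishes identically. So the point belongs to the trihyperk\"ahler reduction of \cite[Definition 5.9]{JV}, and it contradicts \cite[Proposition 7.1]{JV}.

The argument of \cite{JV} also fails earlier. Proposition 6.1 there says that the real moment map is constant along every section with $\mu(X)=0$. The section $x=(2z,w,0,0)$, $\xi=(0,0,z,2w)$ is a counterexample.
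\end{remark}

\section{Interpolation at roots of unity}\label{roots}

\subsection{Admissible sets}

Let $C_n$ be the group of $n$-th roots of unity. An \emph{interval} is a finite, possibly empty, set of consecutive integers. A \emph{double interval} is a union of two intervals. For a Laurent polynomial $P=\sum P_ey^e$, put $\supp P=\{e\mid P_e\neq0\}$.

For finite sets $Z\subset\C^*$ and $S\subset\mathbb Z$ of equal size, put
\[
\Delta(Z,S)=\det(z^e)_{z\in Z,\ e\in S},
\]
which is defined up to sign. It is non-zero exactly when no non-zero Laurent polynomial supported in $S$ vanishes on $Z$.

\begin{definition}\label{admissible}
A subset $Z\subset C_n$ with $k$ elements is \textbf{admissible} if, for all intervals $I,I'$ with $|I|+|I'|=k$, every Laurent polynomial supported in $I\cup I'$ and vanishing on $Z$ is divisible by $y^n-1$.
\end{definition}

We need admissible sets which also satisfy
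\begin{equation}\label{sums}
\sum_{z\in Z}z^j=\frac{4^j}{2}\qquad (j=1,2,3,4).
\end{equation}
A coset of $C_N$ with $N\geq5$ contributes zero to each of these sums.

\begin{theorem}\label{existence}
There are an odd integer $k>0$ and an even integer $n_0>2k+1$ with the following property. For every positive multiple $n$ of $n_0$, the group $C_n$ contains an admissible set of $k$ elements satisfying \eqref{sums}.
\end{theorem}

The rest of this section proves the theorem. We use two classical results.

\begin{description}
\item[The hook-content formula] \cite[I.3, Example 4]{Mac}. If every power sum is specialized to the same number $x$, the Schur function $s_\nu$ takes the value $\prod_{(i,j)\in\nu}(x+j-i)/h(i,j)$, where $h(i,j)$ is the hook length.
\item[Mann's theorem] \cite{Ma}. If a sum of $q$ roots of unity vanishes and no non-empty proper subsum vanishes, then the ratio of any two terms has order dividing the product of the primes $\leq q$.
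\end{description}

\subsection{Sets with prescribed power sums}

\begin{lemma}\label{seed}
There is a finite set $Z_0$ of roots of unity satisfying \eqref{sums} such that $\Delta(Z_0,S)\neq0$ for every double interval $S$ of size $|Z_0|$ contained in an interval of size $2|Z_0|$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} We find a set $X$ of roots of unity satisfying \eqref{sums}.

The list formed by $2$ copies of $C_1$, $3$ of $C_2$, $10$ of $C_3$ and $30$ of $C_4$ has power sums $2,8,32,128$, as required. To remove repetitions, choose two primes $p,p'\geq5$ for each entry $z$, using no prime twice. Replace $z$ by the numbers $z\zeta$, where $\zeta$ runs over the primitive $pp'$-th roots of unity. Since $\sum\zeta^j=1$ for $1\leq j\leq4$, the four power sums do not change. The new numbers are distinct, because the order of $z\zeta$ determines $pp'$. Call this set $X$, and put $m=|X|\geq128$.

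\textbf{Step 2:} We adjoin general cosets of $C_5$.

The list $Z(\tau)=X\cup\tau_1C_5\cup\dots\cup\tau_mC_5$ has $6m$ entries and satisfies \eqref{sums}. It is enough to show that $\Delta(Z(\tau),S)$ is a non-zero Laurent polynomial in $\tau$ for each double interval $S$ of size $6m$. Indeed, up to translation, the lemma involves only finitely many $S$. Tuples of roots of unity are Zariski dense, so one of them makes all these determinants non-zero. The entries of $Z(\tau)$ are then automatically distinct.

When all $|\tau_i|=1$, replacing $S$ by $-S$ conjugates the determinant. So we may assume that $S=I\cup I'$, where $I$ starts at $0$, $|I|\geq3m$, and $I'$ lies above $I$.

Take the Laplace expansion along the $5m$ rows given by the cosets. Apply the Fourier transform of $C_5$ to the rows of each coset. The minor with columns $T\subset S$ is then seen to vanish unless $T$ has $m$ elements in every class modulo $5$. In that case it is a non-zero constant times
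\[
\prod_{\rho \bmod 5}\det(\tau_i^{\,e})_{1\leq i\leq m,\ e\in T,\ e\equiv\rho}\,.
\]
This is a non-zero homogeneous polynomial of degree $\sum_{e\in T}e$.

Let $r\in\{0,\dots,4\}$ be the residue of $|I'|$ modulo $5$. Each class contains as many elements of $S$ as of $[0,6m-r-1]$, except for $r$ classes which contain one more. In particular, each contains at least $m$. The degree above is therefore maximal for exactly one $T$, which consists of the $m$ largest elements of $S$ in each class. Its complement is
\[
S'=[0,m-r-1]\cup R,\qquad R\subset[m-r,m-r+4],\quad |R|=r.
\]
It remains to prove that the complementary minor $\Delta(X,S')$ is non-zero.

\textbf{Step 3:} This minor is the Vandermonde determinant of $X$ times $s_\nu(X)$, where $\nu$ has at most $r$ parts, each at most $5-r$. The Jacobi--Trudi determinant for $s_\nu$ involves only complete symmetric functions of degree at most $4$. So $s_\nu$ is a polynomial in the first four power sums. By \eqref{sums}, homogeneity and the hook-content formula,
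\[
s_\nu(X)=4^{|\nu|}\prod_{(i,j)\in\nu}\frac{\frac12+j-i}{h(i,j)}\neq0. \qedhere
\]
\end{proof}

\subsection{Adding a large coset}

Fix $Z_0$ as in Lemma \ref{seed}, and put
\[
N=|Z_0|-1,\qquad k=2N+1.
\]
The admissible set will be the union of $Z_0$ and one coset of $C_N$. We first treat a general coset.

\begin{lemma}\label{coset}
Let $I,I'$ be intervals with $|I|+|I'|=k$, and let $\eta\in\C^*$. Assume that $\eta\neq1$ or that $I\cap I'=\emptyset$. Then, for general $\tau\in\C^*$, the square linear system
\begin{equation}\label{system}
\begin{gathered}
P=Q \ \text{ on } Z_0,\qquad P=\eta Q \ \text{ on } \tau C_N,\\
\supp P\subset I,\qquad \supp Q\subset I'
\end{gathered}
\end{equation}
has only the solution $P=Q=0$.
\end{lemma}

\begin{proof}
Exchanging $P$ with $Q$ and inverting $\eta$ if necessary, we may assume that $|I|>N\geq|I'|$. The substitution $y\mapsto1/y$ replaces $Z_0$ by its complex conjugate, which also satisfies Lemma \ref{seed}. So, if $I'$ is non-empty, we may assume that its midpoint is not below that of $I$. Then
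\[
\max I-\min I'\leq(k-2)/2<N.
\]
Let $T$ consist of the largest element of $I\cup I'$ in each class modulo $N$. By these inequalities, $|T|=N$ and $I'\subset T$.

The polynomial $F=P-\eta Q$ vanishes on $\tau C_N$ if and only if
\[
\sum_{j\geq0}F_{e-jN}\,\tau^{-jN}=0\qquad\text{for all } e\in T.
\]
As $\tau\to\infty$, these equations tend to $P_e=\eta Q_e$ for $e\in T$. It suffices to show that the limiting system has only the zero solution.

If $e\in T$ lies in just one of the two intervals, the limiting equation gives $P_e=Q_e=0$. Hence $Q$ is supported in $I\cap I'$, and $P-Q$ is supported in
\[
S=\big((I\cup I')\setminus T\big)\cup(I\cap I')\subset I.
\]
This set has $k-N=|Z_0|$ elements, and $|I|<2|Z_0|$.

We check that $S$ is a double interval. If $I$ meets $I'$, then $T$ is a final segment of the interval $I\cup I'$, and the claim is clear. Otherwise, let $K$ be the set of the last $N$ elements of $I$. Then $S$ consists of $I\setminus K$ and of those elements of $K$ whose classes occur in $I'$. The latter form either an interval, or an initial and a final segment of $K$. An initial segment of $K$ adjoins $I\setminus K$, so the claim holds in both cases.

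Since $P-Q$ vanishes on $Z_0$, Lemma \ref{seed} gives $P=Q$. Then $(1-\eta)Q_e=0$ for $e\in I\cap I'$, and so $P=Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Choose an even $N_0$ with $Z_0\cup C_N\subset C_{N_0}$. Let $R$ be $N_0$ times the product of the primes $\leq k!$, and put
\[
n_0=R\cdot N!\cdot 2k^2N_0 .
\]
Let $n$ be a positive multiple of $n_0$, and $\zeta$ a primitive $n$-th root of unity. The set $Z=Z_0\cup\zeta C_N\subset C_n$ has $k$ elements and satisfies \eqref{sums}. We show that it is admissible.

\textbf{Step 1:} Let $I,I'$ be as in Definition \ref{admissible}. Suppose that one of them is empty, or that they meet modulo $n$. A Laurent polynomial supported in $I\cup I'$ is then congruent modulo $y^n-1$ to one supported in a single interval of size $k$. The latter is zero if it vanishes on $Z$.

After a translation, we may thus assume that $I$ starts at $0$, that $I'$ starts at some integer $J$, and that they are disjoint modulo $n$. It suffices to prove that $\Delta(Z,I\cup I')\neq0$. Suppose the contrary.

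\textbf{Step 2:} For $\varepsilon\in C_N$, the row of $\varepsilon\zeta$ has entries $\varepsilon^e\zeta^e$ in the columns $e\in I$, and $\varepsilon^{J+e}\zeta^{e+J}$ in the columns $J+e\in I'$. In both cases $0\leq e<k$. Expanding the determinant over the $k!$ permutations $\pi$ gives
\[
\sum_\pi\theta_\pi\,\zeta^{\gamma_\pi+Jb_\pi}=0,\qquad
\theta_\pi\in C_{N_0},\quad 0\leq\gamma_\pi<k^2,\quad 0\leq b_\pi\leq N.
\]
Here $\gamma_\pi$ is the sum of the numbers $e$ over the rows of $\zeta C_N$, and $b_\pi$ counts those of these rows which $\pi$ matches with $I'$.

Partition the sum into minimal vanishing subsums. Let $(\gamma,b)$ be the difference of the pairs $(\gamma_\pi,b_\pi)$ for two terms of the same subsum. By Mann's theorem, $n/R$ divides $\gamma+Jb$.

If $b=0$, this forces $\gamma=0$. If $b\neq0$, then $b$ divides $N!$, hence $n/R$, hence $\gamma$. The integer $\alpha=-\gamma/b$ then satisfies
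\[
|\alpha|<k^2,\qquad \alpha\equiv J \pmod{2k^2N_0}.
\]
At most one integer has these two properties. So $\alpha$ is the same for all such pairs of terms, in all the subsums. If no pair has $b\neq0$, put $\alpha=J$. In either case, $\alpha\equiv J\pmod{N_0}$, and $\gamma_\pi+\alpha b_\pi$ is constant on each subsum.

\textbf{Step 3:} It follows that
\[
\sum_\pi\theta_\pi\,\zeta^{\gamma_\pi+Jb_\pi}\,x^{\gamma_\pi+\alpha b_\pi}=0
\qquad\text{for all } x\in\C^*.
\]
Put $\eta=\zeta^{J-\alpha}$ and $\tau=\zeta x$. For $z\in Z_0$ and $\varepsilon\in C_N$ we have
\[
z^{\alpha+e}=z^{J+e},\qquad
\eta\,(\varepsilon\tau)^{\alpha+e}=\varepsilon^{J+e}\zeta^{e+J}x^{e+\alpha}.
\]
So the last sum is, up to sign, the determinant of \eqref{system} for the intervals $I$ and $I'+\alpha-J$. If $\eta=1$, then $\alpha\equiv J\pmod n$ and these intervals are disjoint. Lemma \ref{coset} therefore applies, and the determinant is non-zero for general $x$. This is a contradiction.
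\end{proof}

\section{Rank $2$ bundles and admissible sets}

\subsection{The construction}

Let $Z\subset C_n$ have $k\geq1$ elements, where $n>2k+1$. Let $s,t,u,v$ be coordinates on $\CP^3$, and put
\[
y=\frac{uv}{st},\qquad a(y)=\prod_{z\in Z}\Big(1-\frac yz\Big),\qquad
A=(st)^ka(y),\qquad D=\frac{(st)^n-(uv)^n}{A}.
\]
Then $A$ and $D$ are forms of degrees $2k$ and $2n-2k$. The matrix
\[
(p_{ij})=\begin{pmatrix}
0&A&s^n&u^n\\
-A&0&v^n&t^n\\
-s^n&-v^n&0&D\\
-u^n&-t^n&-D&0
\end{pmatrix}
\]
defines an $\cO$-valued skew form on $\cO(-k)^2\oplus\cO(k-n)^2$. It vanishes nowhere, and its Pfaffian $AD-s^nt^n+u^nv^n$ is zero. So it has rank $2$ at every point.

Let $E=E_Z$ be the quotient by the kernel of this form. It is a symplectic bundle of rank $2$, so $c_1(E)=0$. It is generated by sections
\[
\sigma_1,\sigma_2\in H^0(E(k)),\qquad \sigma_3,\sigma_4\in H^0(E(n-k)),
\]
with $\sigma_i\wedge\sigma_j=p_{ij}$. Pairing with each $\sigma_j$ verifies the relation
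\begin{equation}\label{relation}
t^n\sigma_1-u^n\sigma_2+A\sigma_4=0.
\end{equation}

The zero scheme $Y$ of $\sigma_1$ has ideal sheaf $\cJ_Y=(A,s^n,u^n)$, and is supported on the line $s=u=0$. It is a local complete intersection, so it has no embedded points. The Koszul sequence and its symmetric square are
\begin{gather}
0\to\cO(-k)\to E\to\cJ_Y(k)\to0,\label{koszul}\\
0\to E(-k)\to\Sym^2E\to\cJ_Y^2(2k)\to0.\label{square}
\end{gather}

\begin{lemma}\label{vanishing}
We have $c_2(E)=k(n-k)$ and $H^0(E)=H^0((\Sym^2E)(1))=0$.
\end{lemma}

\begin{proof}
On the chart $t=1$, the ideal of $Y$ is $(A,u^n)$, and $A$ is monic of degree $k$ in $s$. Hence $\deg Y=kn$ and $c_2(E)=kn-k^2$.

Let $f$ be a form of degree less than $n$ which lies in $\cJ_Y^r$, with $r=1$ or $2$. Then $f\in(A^r,s^n,u^n)$ in $\C[s,u,t^{\pm1},v^{\pm1}]$. Grade this ring by the degree in $s,u$. Since $A$ is homogeneous for this grading, we get $f\in(A^r)$. As $A$ is coprime to $tv$, the polynomial $A^r$ divides $f$. So $f=0$ or $\deg f\geq2rk$.

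Thus $H^0(\cJ_Y(k))=H^0(\cJ_Y^2(2k+1))=0$. Now apply \eqref{koszul}, and then \eqref{square}.
\end{proof}

\subsection{The instanton condition}

\begin{proposition}\label{instanton}
If $Z$ is admissible, then $E_Z$ is a mathematical instanton bundle.
\end{proposition}

\begin{proof}
By \eqref{koszul}, $H^1(E(-2))=H^1(\cJ_Y(k-2))$. We must therefore show that every section of $\cO_Y(k-2)$ is the restriction of a form.

The charts $t\neq0$ and $v\neq0$ cover $Y$. A section is represented by elements $f\in\C[s,u,t^{\pm1},v]$ and $g\in\C[s,u,t,v^{\pm1}]$ of degree $k-2$, such that
\[
f-g\in(A,s^n,u^n)\subset\C[s,u,t^{\pm1},v^{\pm1}].
\]
This ideal is homogeneous for the grading by Laurent monomials modulo powers of $y$. So we may assume that $f$ and $g$ are combinations of the monomials
\[
\kappa y^j=s^{m-j}u^jt^{\beta-j}v^{\delta+j}\qquad(0\leq j\leq m),
\]
for a single $\kappa=s^mt^\beta v^\delta$ with $m+\beta+\delta=k-2$. Write $f=\kappa F(y)$ and $g=\kappa G(y)$. Then $j\geq-\delta$ on $\supp F$, and $j\leq\beta$ on $\supp G$.

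Discard from $f$ and $g$ the monomials divisible by $s^n$ or $u^n$. Both supports then lie in $W=\{j\mid m-n<j<n\}$. The condition on $f-g$ says that there is a polynomial $H(y)$ of degree at most $m$, divisible by $a(y)$, whose terms with exponents in $W$ add up to $F-G$.

If $m<k$, then $H=0$. So $f=g$, and this element is a polynomial, as required.

Let $m\geq k$, so that $\beta<-\delta$. If $F$ or $G$ is zero, the section vanishes on a dense open subset of $Y$, and hence on $Y$. Suppose that both are non-zero. Their supports lie in $W\cap[0,m]$, on opposite sides of the gap $\beta<j<-\delta$. The gap is therefore contained in $W\cap[0,m]$, and $H$ has no terms in it. Thus
\[
\supp H\subset[0,\beta]\cup[-\delta,m].
\]
These intervals have total size $m+\beta+\delta+2=k$. By admissibility, $H=(y^n-1)H_1$ with $\deg H_1\leq m-n$. Such a polynomial has no terms with exponents in $W$. Hence $F=G$, which is impossible for non-zero polynomials with disjoint supports.
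\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{obstruction}
If $Z$ satisfies \eqref{sums}, then $H^2(\Sym^2E_Z)\neq0$.
\end{proposition}

\begin{proof}
Conjugating \eqref{sums} gives $\sum z^{-j}=4^j/2$ for $1\leq j\leq4$. So $2\log a(y)$ and $\log(1-4y)$ agree modulo $y^5$, that is,
\[
a(y)^2\equiv1-4y\pmod{y^5}.
\]
Let $\Sigma$ be the non-reduced surface $u^5=0$. Since $n>k\geq128$, relation \eqref{relation} becomes $t^n\sigma_1=-A\sigma_4$ on $\Sigma$. On $\Sigma\cap\{st\neq0\}$ we have $y^5=0$, and therefore
\[
\frac{\sigma_1^2}{s^{2k-1}}
=\frac{s\,a(y)^2\,\sigma_4^2}{t^{2n-2k}}
=\frac{(st-4uv)\,\sigma_4^2}{t^{2n-2k+1}}.
\]
The left side is regular where $s\neq0$, and the right side is regular where $t\neq0$. Together they define a section of $(\Sym^2E)(1)$ on $\Sigma$ minus the point $s=t=u=0$. The section extends over this point, because $\Sigma$ is a Cohen--Macaulay surface. It is non-zero, because $\sigma_1\wedge\sigma_3=s^n$.

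Consider the exact sequence
\[
0\to(\Sym^2E)(-4)\stackrel{u^5}{\longrightarrow}(\Sym^2E)(1)
\to(\Sym^2E)(1)|_\Sigma\to0.
\]
The middle term has no sections, by Lemma \ref{vanishing}. Hence $H^1((\Sym^2E)(-4))\neq0$. As $\Sym^2E$ is self-dual, Serre duality gives the result.
\end{proof}

\section{Case study: moduli spaces of instantons}

\subsection{Moduli space of framed instanton bundles}\label{framedsection}

\begin{lemma}\label{tangent}
At a framed instanton bundle $E$, the Zariski tangent space of $\mathcal F_\ell(r,c)$ has dimension at least $4rc+h^2(\End E)$.
\end{lemma}

\begin{proof}
The first order deformations of the framed bundle form the space $H^1(\End E\otimes\cJ_\ell)$. By Riemann--Roch,
\[
\chi(\End E\otimes\cJ_\ell)=(r^2-4rc)-r^2=-4rc.
\]
Since $E|_\ell$ is trivial, $H^i(\End E\otimes\cJ_\ell)=H^i(\End E)$ for $i=2,3$. Finally, $H^3(\End E)$ is dual to $H^0((\End E)(-4))$, which vanishes because $E$ is trivial on a general line.
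\end{proof}

\begin{proof}[Proof of Theorem \ref{framed} for $r\geq4$, $c\geq6$]
Write $c=d_1+d_2$ with $d_1,d_2\geq3$. On a smooth quadric $Q$, let $Y_1$ be a union of $d_1+1$ lines of one ruling, and $Y_2$ a union of $d_2+1$ lines of the other. The Serre construction gives the 't~Hooft bundles
\[
0\to\cO(-1)\to E_i\to\cJ_{Y_i}(1)\to0,
\]
which are mathematical instanton bundles of charge $d_i$ \cite[Example 3.1.1]{Ha}. By the Grauert--M\"ulich theorem, they are trivial on a general line. After a projective transformation, both are trivial on $\ell$.

The section of $E_i(1)|_Q$ vanishes on the divisor $Y_i$. This gives inclusions $\cO_Q(d_1,-1)\subset E_1|_Q$ and $\cO_Q(-1,d_2)\subset E_2|_Q$, and hence
\[
\cO_Q(d_1-3,\,d_2-3)\subset (E_1\otimes E_2)(-2)|_Q .
\]
So $(E_1\otimes E_2)(-2)$ has a non-zero section on $Q$. It has none on $\CP^3$, as one sees on a general line. Therefore $H^1((E_1\otimes E_2)(-4))\neq0$.

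The bundles $E_i$ are self-dual, so Serre duality gives $H^2(E_1^*\otimes E_2)\neq0$. Now apply Lemma \ref{tangent} to $E_1\oplus E_2\oplus\cO^{r-4}$.
\end{proof}

\subsection{Moduli space of rank $2$ instanton bundles}

\begin{proof}[Proof of Theorem \ref{ranktwo}]
Take $k$, $n$ and $Z$ as in Theorem \ref{existence}. By Lemma \ref{vanishing} and Proposition \ref{instanton}, $E=E_Z$ is a mathematical instanton bundle of charge $c=k(n-k)$. This number is odd, and it takes infinitely many values as $n$ varies. Since $\End E=\cO\oplus\Sym^2E$, Proposition \ref{obstruction} gives $H^2(\End E)\neq0$.

Stability gives $h^0(\End E)=1$ and $h^3(\End E)=0$. By Riemann--Roch,
\[
\dim T_E\,\mathcal I(c)=h^1(\End E)=8c-3+h^2(\End E)>8c-3.
\]
So the moduli scheme is not smooth of dimension $8c-3$ at $E$. By Tikhomirov's theorem \cite[Theorem 1.1]{T}, it is integral of that dimension. Hence $E$ is a singular point of the variety $\mathcal I(c)$.
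\end{proof}

To finish the proof of Theorem \ref{framed}, move this bundle $E$ by a projective transformation so that it is trivial on $\ell$, and apply Lemma \ref{tangent} to $E\oplus\cO^{r-2}$.

\begin{thebibliography}{HKLR}

\bibitem[Bi]{Bi} R. Bielawski, \emph{Twistor quotients of hyperk\"ahler manifolds}, arXiv:math/0006142.

\bibitem[BP]{BP} R. Bielawski, C. Peternell, \emph{Jumps, folds and hypercomplex structures}, arXiv:1903.01842.

\bibitem[CTT]{CTT} I. Coand\u a, A. Tikhomirov, G. Trautmann, \emph{Irreducibility and smoothness of the moduli space of mathematical 5-instantons over $\mathbb P_3$}, Internat. J. Math. \textbf{14} (2003); arXiv:math/0206064.

\bibitem[FJ]{FJ} I. Frenkel, M. Jardim, \emph{Complex ADHM equations and sheaves on $\mathbb P^3$}, J. Algebra \textbf{319} (2008).

\bibitem[HT]{HT} M. Halic, R. Tajarod, \emph{On the rationality of the moduli space of instanton bundles on the projective 3-space}, arXiv:1805.06414.

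\bibitem[Ha]{Ha} R. Hartshorne, \emph{Stable vector bundles of rank 2 on $\mathbb P^3$}, Math. Ann. \textbf{238} (1978), 229--280.

\bibitem[HL]{HL} M. Hauzer, A. Langer, \emph{Moduli spaces of framed perverse instantons on $\mathbb P^3$}, Glasgow Math. J. \textbf{53} (2011), 51--96.

\bibitem[Hi]{Hi} N. Hitchin, \emph{Polygons and gravitons}, Math. Proc. Cambridge Philos. Soc. \textbf{85} (1979), 465--476.

\bibitem[HKLR]{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om, M. Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987), 535--589.

\bibitem[JV]{JV} M. Jardim, M. Verbitsky, \emph{Trihyperk\"ahler reduction and instanton bundles on $\CP^3$}, Compositio Math. \textbf{150} (2014), 1836--1868; arXiv:1103.4431.

\bibitem[KO]{KO} P. Katsylo, G. Ottaviani, \emph{Regularity of the moduli space of instanton bundles $MI_{\mathbb P^3}(5)$}, Transform. Groups \textbf{8} (2003), 147--158.

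\bibitem[KPR]{KPR} N. Mohan Kumar, C. Peterson, A. P. Rao, \emph{Construction of low rank vector bundles on $\mathbb P^4$ and $\mathbb P^5$}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd edition, Oxford University Press, 1995.

\bibitem[Ma]{Ma} H. B. Mann, \emph{On linear relations between roots of unity}, Mathematika \textbf{12} (1965), 107--117.

\bibitem[MNS]{MNS} M. Murray, P. Norbury, M. Singer, \emph{Hyperbolic monopoles and holomorphic spheres}, arXiv:math/0111202.

\bibitem[T]{T} A. S. Tikhomirov, \emph{Moduli of mathematical instanton vector bundles with odd $c_2$ on projective space}, Izv. Math. \textbf{76} (2012); arXiv:1101.3016.

\end{thebibliography}

\end{document}
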